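\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rema}{Remark}
\newtheorem{defin}{Definition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\DC}{{\rm DC}}
\newcommand{\id}{{\rm id}}

\begin{document}
\title[Sharp linearization of commuting circle diffeomorphisms]{Sharp regularity in the linearization of commuting circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that commuting $C^k$ circle diffeomorphisms whose rotation numbers are simultaneously Diophantine with exponent $\nu<k-1$ are conjugated to rotations by a diffeomorphism of class $C^{k-\nu}$ (of Zygmund class if $k-\nu$ is an integer). Both the threshold $k>1+\nu$ and the loss of $\nu$ derivatives are optimal. This answers a question of Fayad and Khanin \cite{FK}.
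\end{abstract}

\maketitle

\section{Introduction}

This paper determines how many derivatives are needed, and how many are lost, when one linearizes $d$ commuting circle diffeomorphisms. If the rotation numbers satisfy the simultaneous Diophantine condition (\ref{dioph}) with exponent $\nu$, then any regularity $k>1+\nu$ is sufficient, and the loss is exactly $\nu$ (Theorems \ref{main} and \ref{sharp}).

The subject goes back to Moser \cite{M}, who linearized $C^\infty$ families close to rotations. He also observed that (\ref{dioph}) can hold while every element of the group has a Liouville rotation number, so that the theory of a single map does not apply. Fayad and Khanin \cite{FK} removed the closeness assumption. Their proof switches from one element of the group to another along strings of continued fraction denominators, and the number of derivatives it uses grows rapidly with $d$. They left open the problem of finding the optimal regularity that guarantees a $C^1$ conjugacy under a given simultaneous Diophantine condition.

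In finite smoothness, Petkovi\'c \cite{P} recently treated pairs of class $C^{2+\alpha}$ by renormalization along the Brun algorithm. He obtains a $C^1$ conjugacy for almost every rotation vector, and a $C^{1+\gamma}$ conjugacy, for some $\gamma>0$, under a bounded type condition and a summability condition. Below $C^2$, Deroin, Kleptsyn and Navas \cite{DKN} (see also \cite{KN}) proved that $d$ commuting $C^k$ diffeomorphisms with independent rotation numbers are \emph{topologically} conjugated to rotations if $k>1+1/d$, and that wandering intervals can occur if $k<1+1/d$.

We also recall what is known for one diffeomorphism, in which case $\nu\ge1$. The global theorem is due to Herman \cite{H} and Yoccoz \cite{Y}. Katznelson and Ornstein \cite{KO} obtained a $C^{k-\nu-\varepsilon}$ conjugacy for all $k>1+\nu$ and $\varepsilon>0$; see also \cite{SK}. Khanin and Teplinsky \cite{KT} and Teplinsky \cite{T} removed the $\varepsilon$ when $1<\nu<2$ and $k<2+\nu$. For $\nu=1$ and $k=2$, Herman showed that the conjugacy need not be $C^1$; see \cite{LW} for an account and for refinements. As far as we know, the absence of an $\varepsilon$ in Theorem \ref{main} for all $k$ and $\nu$ is new even when $d=1$.

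\section{Results}

Let $\T=\R/\Z$ and $R_\alpha(x)=x+\alpha$. For $\theta\in\R^d$, $d\geq1$, put $\|q\theta\|=\max_i{\rm dist}(q\theta_i,\Z)$. We write $\theta\in\DC(\nu)$ if there is $\gamma>0$ such that
\begin{equation}\label{dioph}
\|q\theta\|\ge\gamma q^{-\nu}\qquad\text{for all integers } q\ge1 .
\end{equation}
By Dirichlet's theorem this forces $\nu\ge1/d$.

For non-integer $k$, $C^k$ is the usual H\"older class. For $s=m+\alpha$ with $m$ an integer and $0<\alpha\le1$, the H\"older--Zygmund class $\Lambda^s$ consists of the $u\in C^m$ such that
$$D^mu(x+y)+D^mu(x-y)-2D^mu(x)=O(|y|^\alpha).$$
Thus $\Lambda^s=C^s$ if $s\notin\N$, and $C^s\subset\Lambda^s\subset C^{s-\varepsilon}$ if $s\in\N$.

A \emph{$C^k$ action with rotation vector $\theta$} is a family $f_1,\dots,f_d$ of commuting orientation preserving $C^k$ diffeomorphisms of $\T$ with rotation numbers $\theta_1,\dots,\theta_d$. A \emph{linearization} is an orientation preserving homeomorphism $h$ with $h\circ f_i\circ h^{-1}=R_{\theta_i}$ for all $i$. If $\theta\notin\Q^d$ it is unique up to a rotation. The action is \emph{$\Lambda^s$-linearizable} (\emph{$C^1$-linearizable}) if $h$ exists and is a diffeomorphism of that class.

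\begin{theo}\label{main}
Let $\theta\in\DC(\nu)$ and let $k>1+\nu$ be a real number. Then every $C^k$ action with rotation vector $\theta$ is $\Lambda^{k-\nu}$-linearizable.
\end{theo}

Letting $k\to\infty$ gives the theorem of \cite{FK}. Almost every $\theta$ lies in $\DC(\nu)$ for all $\nu>1/d$. For such $\theta$, the condition $k>1+1/d$ of the Denjoy theorem of \cite{DKN} already gives a conjugacy of class $C^{k-1/d-\varepsilon}$.

\begin{theo}\label{sharp}
Let $k>1$ and $\theta\notin\Q^d$.
\begin{itemize}
\item[(a)] If $1<s<k$ and $\theta\notin\DC(k-s)$, some $C^k$ action with rotation vector $\theta$ is not $\Lambda^s$-linearizable.
\item[(b)] Suppose that $\liminf_{q\to\infty}q^{k-1}\|q\theta\|$ is finite. If $k\in\N$ and $d\ge2$, suppose that it is zero. Then some $C^k$ action with rotation vector $\theta$ is not $C^1$-linearizable.
\end{itemize}
In both cases the action has a continuous linearization.
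\end{theo}

Theorems \ref{main} and \ref{sharp}(a) give an exact criterion for each rotation vector.

\begin{cor}
Let $k>s>1$ and $\theta\notin\Q^d$. All $C^k$ actions with rotation vector $\theta$ are $\Lambda^s$-linearizable if and only if $\theta\in\DC(k-s)$.
\end{cor}

The next statement answers the question of \cite{FK}.

\begin{cor}\label{c1}
Let $k>1$ and $\nu\ge1/d$. All $C^k$ actions with rotation vector in $\DC(\nu)$ are $C^1$-linearizable if and only if $k>1+\nu$.
\end{cor}

\begin{rema}
For an individual $\theta$, $C^1$-linearizability of all $C^k$ actions is decided here except possibly at the single value $k=1+\inf\{\nu:\theta\in\DC(\nu)\}$, where Theorem \ref{sharp}(b) covers only some vectors. We do not address the optimal arithmetic condition in the analytic category.
\end{rema}

\section{Plan of the proof of Theorem \ref{main}}

As in \cite{H,Y,FK}, we first obtain a $C^1$ conjugacy and then improve its regularity. We use no continued fraction algorithm. The basic objects are the intervals of invariant measure $\delta$, called $\delta$-cells, and the largest length $M(\delta)$ of such an interval.

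For one diffeomorphism, distortion is controlled because the iterates of a cell are disjoint for a long time. For a group we are free to choose the order in which the generators are applied, and Section \ref{paths} finds good orders. If $\nu<1$ we take a random path in $\Z^d$, an idea from \cite{DKN}. If $\nu\ge1$ we work at the \emph{regular} scales of Section \ref{prelim}. There the non-divergence theorem of Kleinbock and Margulis \cite{KM} provides directions in $\R^d$ along which the images of a cell have bounded overlap.

Section \ref{secC1} compares the displacements of two group elements with small translation numbers. The outcome, (\ref{rec}), is a version for groups of Yoccoz's recurrence \cite{Y}, with an almost optimal error term. Two ideas in its proof come from \cite{Y}: distortion is first estimated on the shortest cell, and a displacement that is nearly periodic and nearly polynomial is nearly constant. Cross-ratio distortion is used as in \cite{KT}. To reach the right exponent we replace each generator along the path by its Taylor polynomial and estimate the composition in a large complex disc. The recurrence is then exploited through the exponent $\ln M(\delta)/\ln\delta$, as in \cite{Y,FK,KT}.

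In Section \ref{higher}, convexity inequalities, used in the spirit of \cite{H,Y}, show that the $C^k$ seminorm of a group element grows at most linearly with its word length. Each dyadic block of the conjugacy is then recovered from one well chosen group element. Section \ref{secsharp} proves Theorem \ref{sharp} by successive conjugations.

\section{Preliminary: cells and regular scales}\label{prelim}

Until the end of Section \ref{higher} we fix an action as in Theorem \ref{main}. The letters $C,c$ and the symbol $O(\cdot)$ stand for positive constants that depend only on the action and on $k,\nu,\gamma$. The supremum norm is $\|\cdot\|_0$.

\subsection{The topological conjugacy}
Let $d'\ge1$ be the dimension of the span of the $\theta_i$ in $\R/\Q$. Reorder so that $1,\theta_1,\dots,\theta_{d'}$ are independent over $\Q$. Dirichlet's theorem applied to these $d'$ numbers shows that $\nu\ge1/d'$, so $k>1+1/d'$. By Denjoy's theorem if $d'=1$, and by the theorem of \cite{DKN} quoted in the introduction if $d'\ge2$, $f_1$ is topologically conjugated to $R_{\theta_1}$. A circle homeomorphism that commutes with an irrational rotation is a rotation, so the conjugacy is a linearization $h$.

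Let $\phi$ be a lift of $h^{-1}$, and let $F_i$ be the lift of $f_i$ with translation number $\theta_i$. An element $g=(n_0,n)$ of $G=\Z\times\Z^d$ acts on $\R$ by $F^n+n_0$, where $F^n=F_1^{n_1}\cdots F_d^{n_d}$. We write $G$ multiplicatively and put
$$|g|=|n_1|+\dots+|n_d|,\qquad \rho(g)=n_0+n\cdot\theta,\qquad \psi_g=g-\id .$$
Then $g(\phi(x))=\phi(x+\rho(g))$.

A \emph{$\delta$-cell} is an interval $\phi([x,x+\delta])$. The group permutes the $\delta$-cells. Their maximal length $M(\delta)$ satisfies $M(\delta)\ge\delta$, and it tends to $0$ with $\delta$. If $\rho(t)=\delta>0$, the $\delta$-cells are the intervals $[y,ty]$, and $M(\delta)=\max\psi_t$.

A \emph{path} to $g$ is a sequence $w_0=\id,w_1,\dots,w_L=g$ such that each $s_j=w_jw_{j-1}^{-1}$ has $|s_j|\le1$. Up to integer translations, it is a nearest neighbour path in $\Z^d$. The derivatives $Ds_j$ belong to a fixed finite set of functions.

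\subsection{Transference}

\begin{Lemma}\label{transf}
There is an integer $K=K(d)$ with the following property. If $N,L\ge1$ and $\|q\theta\|\ge1/L$ for $1\le q\le N$, then for each $x\in\R$ there is $g\in G$ with $|g|\le KL$ and $|\rho(g)-x|\le K/N$.
\end{Lemma}

\begin{proof}
The lattice $\{(N(n_0+n\cdot\theta),n/L)\}\subset\R^{d+1}$ has dual $\{(q/N,L(p-q\theta)):q\in\Z,\ p\in\Z^d\}$, whose nonzero vectors have norm at least $1$. The product of the covering radius of a lattice and the length of the shortest nonzero vector of its dual is bounded in terms of the dimension \cite{B}. So the first lattice has a point at bounded distance from $(Nx,0)$.
\end{proof}

With (\ref{dioph}) this gives, for all $x\in\R$ and $0<\delta\le1$,
\begin{equation}\label{dense}
\text{there is $g\in G$ with }\ |\rho(g)-x|\le\delta,\quad |g|\le C\delta^{-\nu}.
\end{equation}

\begin{defin}
A number $\delta\in(0,1)$ is \emph{regular} if $\|q\theta\|\ge\delta/(16K)$ for $1\le q\le4K/\delta$. An element $t\in G$ is \emph{regular} if $\rho(t)$ is regular and $|t|\le64K^2/\rho(t)$.
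\end{defin}

By Lemma \ref{transf}, if $\delta$ is regular then for all $x\in\R$
\begin{equation}\label{dense2}
\text{there is $v\in G$ with }\ |\rho(v)-x|\le\delta/4,\quad |v|\le16K^2/\delta .
\end{equation}

\begin{Lemma}\label{next}
Assume $\nu\ge1$. For every large $N$ there is a regular $t$ with $|t|\le8KN$ and $cN^{-\nu}\le\rho(t)\le8K/N$.
\end{Lemma}

\begin{proof}
Let $\epsilon=\min_{1\le q\le N}\|q\theta\|$, so that $\epsilon\ge\gamma N^{-\nu}$. If $\epsilon\ge1/N$, Lemma \ref{transf} gives $t$ with $|t|\le KN$ and $4K/N\le\rho(t)\le6K/N$, and this $t$ is regular.

Suppose $\epsilon<1/N$, and write $\epsilon=|q\theta-p|_\infty=|q\theta_i-p_i|$ with $q\le N$. Take $t=(F_i^q-p_i)^{\pm8K}$, with the sign for which $\rho(t)=8K\epsilon$. Then $|t|\le8KN\le64K^2/\rho(t)$. It remains to exclude $|q'\theta-p'|_\infty<\epsilon/2$ with $1\le q'\le1/(2\epsilon)$. In that case $|q'p-qp'|_\infty<q\epsilon/2+q'\epsilon<1$, so $p'/q'=p/q$. Hence $|q'\theta-p'|_\infty=\epsilon q'/q$ and $q'<q$, which contradicts the definition of $\epsilon$.
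\end{proof}

\section{Paths with small overlap}\label{paths}

\begin{prop}\label{overlap}
Let $\delta$ be regular and $g\in G$. There is a path $(w_j)$ to $g$ with $|w_j|\le C|g|$ such that, for every union $J$ of $R$ consecutive $\delta$-cells and every $a\ge1$,
\begin{equation}\label{sum}
\sum_j|w_jJ|^a\le CR^a(1+\delta|g|)M(\delta)^{a-1}.
\end{equation}
\end{prop}

We use the following special case of \cite[Theorem 5.2]{KM}; see also Lemma 3.1 and Proposition 3.2 there. \emph{Let $U\subset\R^{d-1}$ be a ball, and let $H:\R^{d-1}\to GL_{d+1}(\R)$ be a map all of whose minors are affine functions. Suppose that $\sup_{y\in U}|H(y)\omega|\ge c_0$ whenever $\omega$ is the exterior product of a basis of a nonzero primitive subgroup of $\Z^{d+1}$. Then, for some $y\in U$, all nonzero vectors of $H(y)\Z^{d+1}$ have norm at least $c_1=c_1(d,c_0)>0$.}

\begin{proof}
For $y=(y_2,\dots,y_d)$ let $H(y)$ be the unimodular matrix whose rows are the linear forms
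$$\xi_0=(n_0+n\cdot\theta)/\delta,\qquad\xi_1=\delta n_1,\qquad\xi_i=n_i-y_in_1\quad(2\le i\le d).$$
Suppose $d\ge2$ and fix a ball $U$. Let $\mathcal L$ be a primitive subgroup of rank $j$, with exterior product $\omega$. The coordinates of $H(y)\omega$ are the numbers $\xi_I(\omega)$, where $\xi_I=\bigwedge_{i\in I}\xi_i$ and $|I|=j$. They are affine in $y$. It is therefore enough to bound from below one coefficient of one of them. Put $\mathbf e_0=(1,0,\dots,0)$.

If $\mathbf e_0\notin\mathcal L$ and $j\le d-1$, the projection of $\mathcal L$ to $\Z^d$ has rank $j$. All its $j\times j$ minors occur, up to sign, among the coefficients of the $\xi_I(\omega)$ with $I\subset\{2,\dots,d\}$. One of these minors is a nonzero integer.

If $\mathbf e_0\in\mathcal L$ and $j\le d$, then $\omega=\mathbf e_0\wedge\omega'$ with $\omega'\in\bigwedge^{j-1}\Z^d$. We have $\xi_{\{0\}\cup I}(\omega)=\delta^{-1}\xi_I(\omega')$, and the same argument applies to $\omega'$.

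If $\mathbf e_0\notin\mathcal L$ and $j=d$, then $\mathcal L=\{qn_0+p\cdot n=0\}$ with $(q,p)$ primitive and $q\ge1$. In this case
$$\xi_{\{1,\dots,d\}}(\omega)=\pm\delta q,\qquad \xi_{\{0,2,\dots,d\}}(\omega)=\pm\delta^{-1}(q\theta-p)\cdot(1,y).$$
Since $\delta$ is regular, $\max(\delta q,|q\theta-p|_\infty/\delta)\ge1/(16K)$.

If $j=d+1$, then $|H(y)\omega|=1$.

So every ball $U$ contains a point $y$ for which the lattice $H(y)\Z^{d+1}$ is $c$-separated, with $c$ depending only on $U$ and $d$. Use $d$ fixed small balls centred at the vertices of a simplex. We get $d$ such points $y$, for which the vectors $(1,y)$ form a basis of $\R^d$ with bounded norms and determinant bounded away from $0$. For $d=1$ there is no parameter, and the separation follows directly from regularity.

Let $g=(n_0,n)$. Join $0$ to $n$ by $d$ segments in these directions, each of length $O(|g|)$. Follow this broken line at bounded distance by a self-avoiding nearest neighbour path in $\Z^d$. Consider the vertices $n'$ close to one segment for which $n'\cdot\theta$ lies in a given arc of $\T$ of length $\delta$. For suitable integers $n'_0$, the points $H(y)(n_0',n')$ lie in a box with one side $O(1+\delta|g|)$ and all other sides $O(1)$. So there are $O(1+\delta|g|)$ such vertices.

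It follows that the images $w_jI$ of a $\delta$-cell $I$ cover each point of $\T$ at most $C(1+\delta|g|)$ times. Hence $\sum_j|w_jJ|\le CR(1+\delta|g|)$. As $|w_jJ|\le RM(\delta)$, we get (\ref{sum}).
\end{proof}

\begin{prop}\label{random}
Fix $\kappa$ with $\nu<\kappa\le1$. Let $0<\delta<1$, let $J$ be a $\delta$-cell, and let $|g|\le A\delta^{-\nu}$ with $A\ge1$. Then some path $(w_j)$ to $g$ satisfies
$$\sum_j|w_jJ|^\kappa\le CA\,M(\delta)^{\kappa-\nu}.$$
\end{prop}

\begin{proof}
Write $M=M(\delta)$. Let $Q$ be a cube in $\Z^d$ of side comparable to $R\ge1$, and put $\delta_1=\max(\delta,R^{-1/\nu})$. Let $Z$ be the set of $n\in Q$ for which $n\cdot\theta$ lies in a given arc of length $\delta$. We claim that $\#Z\le C\delta_1R^d$. We may assume $\delta_1<1/10$. By (\ref{dense}) there are $\lfloor1/(4\delta_1)\rfloor$ vectors $m\in\Z^d$ with $|m|\le CR$ such that the points $m\cdot\theta$ are $2\delta_1$-separated in $\T$. The sets $Z+m$ are disjoint and lie in a cube of side $CR$, which proves the claim. Consequently the mean of $|F^nJ|$ over $n\in Q$ is at most
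\begin{equation}\label{mean}
\min(M,C\delta_1)\le C\delta+C\min(M,R^{-1/\nu}).
\end{equation}

Put $T=A\delta^{-\nu}$, and choose $z$ uniformly in $\Z^d\cap[-T,T]^d$. Let $a$ be either $0$ or the $\Z^d$-component of $g$. Join each of these two points $a$ to $z$ by a self-avoiding lattice path at bounded distance from the segment $[a,z]$. If this path visits $n\ne a$, then $|n-a|\le CT$, and $z$ lies within $CT/|n-a|$ of the line through $a$ and $n$. So $n$ is visited with probability $O((1+|n-a|)^{1-d})$.

Group the points $n$ according to the dyadic size $R$ of $1+|n-a|$. By (\ref{mean}) and the concavity of $x^\kappa$, the expectation of $\sum_j|w_jJ|^\kappa$ is at most
$$C\sum_{R=2^i\le CT}R\left(\delta^\kappa+\min(M,R^{-1/\nu})^\kappa\right)\le CA\delta^{\kappa-\nu}+CM^{\kappa-\nu}.$$
Since $\delta\le M$, some choice of $z$ gives the required path.
\end{proof}

\section{Proof of $C^1$-conjugation}\label{secC1}

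\begin{prop}\label{C1}
The map $\phi$ is a $C^1$ diffeomorphism, and $D\phi$ is H\"older continuous.
\end{prop}

\subsection{Three elementary lemmas}

\begin{Lemma}\label{comm}
Let $V\subset G$ be such that every real number is within $\delta$ of $\rho(V)$, and let $|\rho(g)|\le\delta$. Suppose that, for each $w\in V\cup\{g\}$, the oscillation of $\ln Dw$ on every $\delta$-cell is at most $\tau$. Then $\|\ln Dg\|_0\le2\tau$.
\end{Lemma}

\begin{proof}
Take $y_0$ with $Dg(y_0)=1$. Given $y$, choose $v\in V$ such that $vy_0$ and $y$ lie in a common $\delta$-cell. From $gv=vg$ we get $\ln Dg(vy_0)=\ln Dv(gy_0)-\ln Dv(y_0)$. The right side has modulus at most $\tau$.
\end{proof}

\begin{Lemma}\label{compare}
Let $\rho(t)>0$, $\lambda=\rho(g)/\rho(t)\in(0,1/2]$, $0\le\tau\le1/2$ and $E\geq0$. Suppose that
$$|\psi_g(z)-\psi_g(y)|\le\tau\psi_g(y)+E\psi_t(y)\qquad\text{for all }z\in[y,ty].$$
Then $\psi_g(y)/\psi_t(y)=\lambda(1+O(\tau+\lambda))+O(E)$.
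\end{Lemma}

\begin{proof}
Let $n=\lfloor1/\lambda\rfloor$. Then $g^ny\le ty<g^{n+1}y$, so
$$\sum_{i=0}^{n-1}\psi_g(g^iy)\le\psi_t(y)\le\sum_{i=0}^{n}\psi_g(g^iy).$$
Apply the hypothesis to each term.
\end{proof}

Given a sequence $t_j\in G$ with $\rho(t_j)>0$, we always write
$$\delta_j=\rho(t_j),\qquad M_j=M(\delta_j),\qquad\psi_j=\psi_{t_j},\qquad\lambda_j=\delta_{j+1}/\delta_j .$$

\begin{Lemma}\label{criterion}
Suppose there are $\eta,B>0$ such that, for all large $j$, we have $M_{j+1}\le M_j/2$, $\delta_{j+1}\ge\delta_j^B$ and, uniformly on $\R$,
\begin{equation}\label{goodstep}
\psi_{j+1}/\psi_j=\lambda_j\left(1+O(M_j^\eta)\right).
\end{equation}
Then Proposition \ref{C1} holds.
\end{Lemma}

\begin{proof}
Consider the difference quotients $q_j(x)=(\phi(x+\delta_j)-\phi(x))/\delta_j=\psi_j(\phi(x))/\delta_j$. By (\ref{goodstep}), $\ln q_j$ converges uniformly. So $\phi$ is $C^1$ with $D\phi>0$. It follows that $M_j\le C\delta_j$ and $\|D\phi-q_j\|_0\le C\delta_j^\eta$. Also $q_j$ is $C/\delta_j$-Lipschitz. For small $r=|x-x'|$, take the last $j$ with $\delta_j\ge\sqrt r$. Then
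$$|D\phi(x)-D\phi(x')|\le C\delta_j^\eta+Cr/\delta_j\le Cr^{\eta/(2B)}+C\sqrt r. \qedhere$$
\end{proof}

\subsection{The case $\nu<1$}
Put $\kappa=\min(k-1,1)$ and $\eta=(\kappa-\nu)/3$. Start from any $t_0$ with $\delta_0>0$ small. Given $t_j$, use (\ref{dense}) to choose $t_{j+1}$ with
$$M_j^\eta\le\lambda_j\le3M_j^\eta,\qquad|t_{j+1}|\le CM_j^{-\eta}\delta_j^{-\nu}.$$
The functions $\ln DF_i^{\pm1}$ are $\kappa$-H\"older. By the chain rule and Proposition \ref{random}, if $|w|\le CM_j^{-\eta}\delta_j^{-\nu}$ then the oscillation of $\ln Dw$ on any $\delta_j$-cell is $O(M_j^{2\eta})$. Lemma \ref{comm} and (\ref{dense}) give $\|D\psi_{j+1}\|_0=O(M_j^{2\eta})$. Lemma \ref{compare}, with $\tau=0$ and $E=CM_j^{2\eta}$, then gives (\ref{goodstep}). In particular $M_{j+1}\le M_j/2$. Since $\delta_{j+1}\ge\delta_j^{1+\eta}$, Lemma \ref{criterion} applies.

\subsection{The case $\nu\ge1$: distortion at a regular scale}
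For the rest of this section put
$$\kappa=k-1>\nu\ge1,\qquad\kappa_0=\min(\kappa,2),\qquad\sigma=(\kappa_0-1)/4,$$
and fix $\eta\in(0,\sigma)$ such that
\begin{equation}\label{eta}
\kappa-3\eta>\nu(1+\eta).
\end{equation}
In this subsection and the next, $t$ is a regular element with $\delta=\rho(t)$ sufficiently small. We write $M=M(\delta)$ and $\tau=M^\sigma$.

\begin{Lemma}\label{dist}
If $|w|\le1/(\tau\delta)$, the oscillation of $\ln Dw$ on every $\delta$-cell is $O(\tau)$. If moreover $|\rho(w)|\le\delta$, then $\|\ln Dw\|_0=O(\tau)$.
\end{Lemma}

\begin{proof}
For $y\ne z$ define
$$\mathcal B_w(y,z)=\ln\frac{w(z)-w(y)}{z-y}-\frac12\ln Dw(y)-\frac12\ln Dw(z).$$
Then $\mathcal B_{ww'}(y,z)=\mathcal B_w(w'y,w'z)+\mathcal B_{w'}(y,z)$. For $|s|\le1$ we have $\mathcal B_s(y,z)=O(|z-y|^{\kappa_0})$. Indeed, on $[y,z]$ the function $\ln Ds$ is within $O(|z-y|^{\kappa_0})$ of its affine interpolant $l$, and the logarithm of the mean of $e^l$ is within $O(|z-y|^2)$ of the mean of $l$.

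Let $I_0$ be a shortest $\delta$-cell and let $R=\lceil1/\tau\rceil$. Let $J=[z_-,z_+]$ be the union of $I_0$ and of $R$ consecutive cells on each side of it. Each component of $J\setminus I_0$ has length at least $R|I_0|$. If $|w|\le2/(\tau\delta)$, then (\ref{sum}) with $a=\kappa_0$ gives
$$b:=\sup_{J\times J}|\mathcal B_w|\le CR^2\tau^{-1}M^{4\sigma}=O(\tau).$$
Let $y<z$ in $I_0$. The inequality $w(z_+)-w(y)>w(z_+)-w(z)$ implies
$$\left(\frac{Dw(y)}{Dw(z)}\right)^{1/2}\ge e^{-2b}\,\frac{z_+-z}{z_+-y}\ge e^{-2b}\frac R{R+1}.$$
Using $z_-$ we get the same bound with $y$ and $z$ exchanged. So $\ln Dw$ has oscillation $O(\tau)$ on $I_0$.

Now let $|w|\le1/(\tau\delta)$ and $|v|\le16K^2/\delta$. The estimate applies to $wv$ and to $v$, so $\ln Dw$ has oscillation $O(\tau)$ on $vI_0$. By (\ref{dense2}), every $(\delta/2)$-cell lies in such an interval $vI_0$. This proves the first assertion. The second follows from Lemma \ref{comm} and (\ref{dense2}).
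\end{proof}

\subsection{The central estimate}

\begin{prop}\label{central}
Let $0<\rho(g)\le\delta$ and $|g|\le8KM^{-\eta}/\delta$. Then, for all $y\in\R$ and $z\in[y,ty]$,
$$|\psi_g(z)-\psi_g(y)|\le C\tau\,\psi_g(y)+CM^{\kappa-1-\eta}\psi_t(y).$$
\end{prop}

\begin{proof}
Fix $y$, and put $I=[y,ty]$, $\ell=|I|$ and $E=M^{\kappa-1-\eta}$. Take the path $w_0,\dots,w_L=g$ of Proposition \ref{overlap}. Since $\eta<\sigma$, Lemma \ref{dist} applies to all the $w_j$ and to $t$. Put $y_j=w_jy$ and $\ell_j=Dw_j(y)\ell$. Then $\ell_j=(1+O(\tau))|w_jI|\le2M$, and (\ref{sum}) gives
\begin{equation}\label{sums}
\sum_j\ell_j^2\le\sum_j\ell_j^{\kappa_0}\le C\tau^3,\qquad\sum_j\ell_j^\kappa\le CE .
\end{equation}
Rescale the maps along the path:
$$S_j(u)=\frac{s_j(y_{j-1}+\ell_{j-1}u)-y_j}{\ell_j},\qquad W_j(u)=S_j\circ\dots\circ S_1(u)=\frac{w_j(y+\ell u)-y_j}{\ell_j}.$$
Let $P_j(u)=u+b_ju^2+\cdots$ be the Taylor polynomial of $S_j$ at $0$ of degree $\lceil k\rceil-1\ge2$. Its coefficient of $u^i$ is $O(\ell_{j-1}^{i-1})$. We have
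\begin{align}
S_j(u)-P_j(u)&=O(\ell_{j-1}^\kappa|u|^k)&&(u\in\R),\label{taylor}\\
1/P_j(u)&=1/u-b_j+O(\ell_{j-1}^2|u|)&&(u\in\mathbb C,\ 0<\ell_{j-1}|u|\le c).\label{inv}
\end{align}

\emph{Step 1: the quadratic terms cancel.} We know that $W_j(1)=|w_jI|/\ell_j=1+O(\tau)$. By (\ref{taylor}) and (\ref{inv}),
$$1/W_j(1)=1/W_{j-1}(1)-b_j+O(\ell_{j-1}^{\kappa_0}).$$
Summing and using (\ref{sums}), we obtain
\begin{equation}\label{bj}
|b_{i+1}+\dots+b_j|\le C\tau\qquad(0\le i<j\le L).
\end{equation}

\emph{Step 2: a complex bound.} Let $R=c_2/\tau$, where $c_2$ is a small constant. Fix $i$ and $u\in\mathbb C$ with $0<|u|\le R$. Define $u_i=u$ and $u_j=P_j(u_{j-1})$ for $j>i$. Suppose that $0<|u_p|\le2R$ for $i\le p<j$. Then $\ell_p|u_p|\le4RM$ is small, and (\ref{inv}), (\ref{bj}) and (\ref{sums}) give
$$|1/u_j-1/u|\le C\tau+CR\tau^3\le1/(2R).$$
Hence $0<|u_j|\le2|u|\le2R$, and the induction continues. Put $T_i=P_L\circ\dots\circ P_{i+1}$ and $T_L=\id$. We have shown that $|T_i|\le2R$ on the disc $|u|\le R$. By Cauchy's estimate, $|DT_i|\le4$ on the disc $|u|\le R/2$.

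\emph{Step 3: approximation by a polynomial of bounded degree.} Let $r=\lceil\kappa/\sigma\rceil$, and put $x_i=(t^iy-y)/\ell$ for $0\le i\le r$. Since $\|\ln Dt\|_0=O(\tau)$, we have $x_i=i+O(\tau)$. For $u\in[0,x_r]$, Lemma \ref{dist} on $r$ consecutive cells gives $0\le W_j(u)\le2r$. By Step 2, (\ref{taylor}) and (\ref{sums}),
$$W_L(u)-T_0(u)=\sum_{j=1}^L\Big(T_j\big(S_j(W_{j-1}(u))\big)-T_j\big(P_j(W_{j-1}(u))\big)\Big)=O(E).$$
By Cauchy's estimates, $T_0$ differs on $[0,2r]$ from its Taylor polynomial of degree $r$ by $O(R^{-r})=O(M^\kappa)$. Also $\ell_L\le2\ell$, by Lemma \ref{dist}. So there is a polynomial $P$ of degree at most $r$ such that
\begin{equation}\label{poly}
\psi_g(y+\ell u)=P(u)+O(E\ell)\qquad(0\le u\le x_r).
\end{equation}

\emph{Step 4: commutation.} For $0\le i\le r$,
$$\psi_g(t^iy)=t^i(gy)-t^i(y)=(1+O(\tau))\psi_g(y).$$
So the polynomial $P-\psi_g(y)$ is $O(\tau\psi_g(y)+E\ell)$ at the $r+1$ points $x_i=i+O(\tau)$. By Lagrange interpolation the same bound holds on $[0,1]$. We conclude with (\ref{poly}).
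\end{proof}

\subsection{End of the proof for $\nu\ge1$}
Start from a regular $t_0$ with $\delta_0$ small. Given $t_j$, let $t_{j+1}$ be given by Lemma \ref{next} with $N=M_j^{-\eta}/\delta_j$. Since $M_j\ge\delta_j$,
\begin{equation}\label{scales}
\lambda_j\le8KM_j^\eta,\qquad\delta_{j+1}\ge c\,\delta_j^{\nu(1+\eta)}.
\end{equation}
Proposition \ref{central} and Lemma \ref{compare} give, uniformly on $\R$,
\begin{equation}\label{rec}
\psi_{j+1}/\psi_j=\lambda_j\left(1+O(M_j^\eta)\right)+O(M_j^{\kappa-1-\eta}).
\end{equation}
Call $j$ \emph{resonant} if $\lambda_j<M_j^{\kappa-1-2\eta}$. If $j$ is not resonant, (\ref{goodstep}) holds. If $j$ is resonant, then $M_{j+1}\le CM_j^{\kappa-2\eta}\le M_j^{\kappa-3\eta}$. In both cases $M_{j+1}\le M_j/2$.

Let $u_j=\ln M_j/\ln\delta_j\in(0,1]$. For resonant $j$, (\ref{eta}) and (\ref{scales}) give $u_{j+1}\ge\Theta u_j$ for a constant $\Theta>1$, provided $\delta_0$ is small. For the other $j$,
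$$\ln\frac1{M_{j+1}}\ge(1-CM_j^\eta)\Big(\ln\frac1{M_j}+\ln\frac1{\lambda_j}\Big)\ge(1-CM_j^\eta)\,u_j\ln\frac1{\delta_{j+1}},$$
that is, $u_{j+1}\ge(1-CM_j^\eta)u_j$. The product $\prod_j(1-CM_j^\eta)$ is positive and $u_j\le1$, so only finitely many $j$ are resonant. Lemma \ref{criterion} applies, and Proposition \ref{C1} is proved. \qed

\section{Higher regularity}\label{higher}

For $a=m+\alpha$ with $m\ge0$ an integer and $0<\alpha\le1$, let $[u]_a$ be the $\alpha$-H\"older constant of $D^mu$. For integer $a$ and $u\in C^a$ this is $\|D^au\|_0$. We use the convexity inequality
$$[u]_a\le C\|u\|_0^{1-a/b}[u]_b^{a/b}\qquad(0<a\le b)$$
for periodic $u$; see \cite[Appendix A]{Ho}.

\subsection{Linear growth of the $C^k$ seminorm}

\begin{Lemma}\label{compo}
Let $\psi$ and $\chi-\id$ be periodic and of class $C^k$, and let $\epsilon=\|D\chi-1\|_0$. Then
$$[\psi\circ\chi]_k\le(1+C\epsilon)[\psi]_k+C\|D\psi\|_0[\chi]_k,$$
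where $C$ depends only on $k$ and on an upper bound for $\epsilon$.
\end{Lemma}

\begin{proof}
Apply Fa\`a di Bruno's formula, and then the product rule for H\"older constants. We find that $[\psi\circ\chi]_k$ is at most $(1+\epsilon)^k[\psi]_k$ plus finitely many terms $C[\psi]_a\prod_{l=1}^p[\chi]_{b_l}$, where
$$p\ge1,\qquad a\ge1,\qquad b_l>1,\qquad(a-1)+\sum_l(b_l-1)=k-1.$$
Put $\vartheta=(a-1)/(k-1)$. By convexity for $D\psi$ and $D\chi-1$, such a term is at most
$$C\epsilon^{p-1}\big(\epsilon[\psi]_k\big)^\vartheta\big(\|D\psi\|_0[\chi]_k\big)^{1-\vartheta}\le C\epsilon[\psi]_k+C\|D\psi\|_0[\chi]_k.\qedhere$$
\end{proof}

For $g\in G$ put $\epsilon(g)=\|Dg-1\|_0$. We have $Dg\circ\phi=D\phi(\cdot+\rho(g))/D\phi$. So Proposition \ref{C1} gives $\alpha_0>0$ such that
\begin{equation}\label{eps}
\epsilon(g)\le C\min(1,|\rho(g)|^{\alpha_0}).
\end{equation}
Since $gg'=g'+\psi_g\circ g'$, Lemma \ref{compo} yields
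\begin{equation}\label{subadd}
[gg']_k\le(1+C\epsilon(g'))[g]_k+(1+C\epsilon(g))[g']_k .
\end{equation}

\begin{prop}\label{linear}
For all $g\in G$ we have $[g]_k\le C|g|$.
\end{prop}

\begin{proof}
If $|g|\ge2$, we can write $g=g_1g_2$ with $|g_1|=\lfloor|g|/2\rfloor$ and $|g_2|=\lceil|g|/2\rceil$. With (\ref{subadd}) and the boundedness of $\epsilon$, this gives a first bound $[g]_k\le C|g|^B$ for some $B\ge1$.

Put $\vartheta=1/(2B)$. For $|g|\ge1$, use (\ref{dense}) to choose $c_g\in G$ with $|c_g|\le C|g|^\vartheta$ such that $\hat g=gc_g$ satisfies $|\rho(\hat g)|\le|g|^{-\vartheta/\nu}$. With $g_1,g_2$ as above, $\hat g=\hat g_1\hat g_2v$, where $v=c_gc_{g_1}^{-1}c_{g_2}^{-1}$. The first bound gives $[v]_k\le C|g|^{1/2}$. Each of $\hat g_1$, $\hat g_2$ and $v$ has translation number $O(|g|^{-\vartheta/\nu})$.

Let $A_j=\sup\{[\hat g]_k:1\le|g|\le2^j\}$. By (\ref{eps}) and (\ref{subadd}),
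$$A_{j+1}\le\big(1+C2^{-j\alpha_0\vartheta/\nu}\big)\big(2A_j+C2^{j/2}\big).$$
Hence $A_j\le C2^j$. Finally $[g]_k\le C[\hat g]_k+C[c_g^{-1}]_k\le C|g|$.
\end{proof}

\subsection{The dyadic blocks of the conjugacy}
Let $\zeta$ be an even smooth function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\Pi_j$ be the Fourier multiplier $\zeta(2^{-j}q)$ on periodic functions. Put $\Delta_0=\Pi_0$ and $\Delta_j=\Pi_j-\Pi_{j-1}$ for $j\geq1$. We use the following standard facts \cite{Tr}. The $\Pi_j$ are uniformly bounded for $\|\cdot\|_0$. For $j\geq1$ and $a>0$ we have $\|\Delta_ju\|_0\le C2^{-ja}[u]_a$ and $[\Delta_ju]_a\le C2^{ja}\|\Delta_ju\|_0$. Finally, $u\in\Lambda^s$ if and only if $\|\Delta_ju\|_0=O(2^{-js})$.

Put $s=k-\nu>1$, $\varphi=\phi-\id$ and $a_j=\|\Delta_j\varphi\|_0$. We know that $a_j\le C2^{-j}$. For $j\ge1$, use (\ref{dense}) to choose $g_j$ with
$$\rho_j:=\rho(g_j)\in[2^{-j-4},2^{-j-3}],\qquad|g_j|\le C2^{j\nu}.$$
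Write $\Psi_j=\psi_{g_j}$. Then $[\Psi_j]_k\le C2^{j\nu}$ by Proposition \ref{linear}, and $\epsilon_j:=\|D\Psi_j\|_0\to0$ by (\ref{eps}). The conjugacy equation reads
$$\varphi(x+\rho_j)-\varphi(x)=\Psi_j(\phi(x))-\rho_j .$$
The functions $\xi\mapsto(e^{2\pi i2^j\rho_j\xi}-1)^{-1}$ are bounded, with all their derivatives, on $1/4\le|\xi|\le4$, uniformly in $j$. So the difference operator on the left can be inverted on the $j$-th block by convolution with a kernel of bounded $L^1$ norm. Therefore
$$a_j\le C\|\Delta_j(\Psi_j\circ\phi)\|_0 .$$

Let $\chi_j=\id+\Pi_j\varphi$. Then $\|D\chi_j\|_0\le C$ and $[\chi_j]_k\le C\sum_{i\le j}2^{ik}a_i$. Moreover
$$\|\Psi_j\circ\phi-\Psi_j\circ\chi_j\|_0\le\epsilon_j\sum_{i>j}a_i,$$
and by Lemma \ref{compo}
$$\|\Delta_j(\Psi_j\circ\chi_j)\|_0\le C2^{-jk}\big(2^{j\nu}+\epsilon_j[\chi_j]_k\big).$$
Together these give
\begin{equation}\label{aj}
a_j\le C2^{-js}+C\epsilon_j\Big(\sum_{i\le j}2^{-(j-i)k}a_i+\sum_{i>j}a_i\Big).
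\end{equation}

For $n\in\N$ put $\omega_j=\min(2^{js},2^{n(s-1)+j})$ and $X_n=\sup_j\omega_ja_j$, which is finite. We have $\omega_j/\omega_i\le2^{(j-i)s}$ for $i\le j$, and $\omega_j/\omega_i\le2^{j-i}$ for $i>j$. Since $s<k$, (\ref{aj}) implies $\omega_ja_j\le C+C\epsilon_jX_n$, with $C$ independent of $n$. Now $C\epsilon_j\le1/2$ for all but finitely many $j$, and the remaining $\omega_ja_j$ are bounded independently of $n$. So $X_n\le C$. Letting $n\to\infty$ gives $a_j\le C2^{-js}$, that is, $\phi\in\Lambda^s$.

The inverse of a $\Lambda^s$ diffeomorphism, $s>1$, is of class $\Lambda^s$. For $s\notin\N$ this is the inverse function theorem. For $s\in\N$ we have $h\in C^{s-1/2}$. So composition with $h$ is bounded on $C^{s-3/2}$ and on $C^{s-1/2}$, hence on $\Lambda^{s-1}$ by interpolation. Then $Dh=(1/D\phi)\circ h\in\Lambda^{s-1}$. This proves Theorem \ref{main}. \qed

\section{Optimality}\label{secsharp}

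\subsection{One conjugation}
Let $\phi$ be the lift of a smooth circle diffeomorphism, and put
$$\Gamma(\phi)=\max D\phi\,/(\min D\phi)^{\lceil k\rceil}\ge1.$$
Let $\beta$ be a smooth periodic function with $\beta(0)=0$, and require $\beta=0$ unless $d=1$. Put $W=1+\beta(\cdot+\theta_1)-\beta$. Let $q\to\infty$ along a sequence on which $\|q\theta\|\to0$, and write $q\theta-p=(\epsilon_1,\dots,\epsilon_d)$ with $p$ a nearest integer vector. For $0<b\le1/2$ define
\begin{equation}\label{chi}
\chi(x)=x+\frac bq\Big(\frac{\sin2\pi qx}{2\pi}+\epsilon_1\beta(x)\cos2\pi qx\Big).
\end{equation}
For large $q$, $\chi$ is a diffeomorphism that fixes $0$ and is $C^0$-close to the identity. Put
$$e_i=\phi\chi R_{\theta_i}\chi^{-1}\phi^{-1}-\phi R_{\theta_i}\phi^{-1}.$$

\begin{Lemma}\label{step}
For $0\le r\le\lceil k\rceil$,
$$|(D^re_i)\circ\phi|\le C\,\Gamma(\phi)\,b\,\|q\theta\|\,q^{r-1}\big(|W|+o(1)\big).$$
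Here $C$ depends only on $k$, and $o(1)$ is uniform in the point and in $b$.
\end{Lemma}

\begin{proof}
Write $o_*$ for any function whose $r$-th derivative is $o(q^r)$ for each $r\ge0$. Then
$$v_i(x):=\chi(x+\theta_i)-\chi(x)-\theta_i=\frac{b\epsilon_i}q\big(W(x)\cos2\pi qx+o_*\big).$$
Let $\Xi(x)=x+\frac b{2\pi}\sin2\pi x$. We have $q\chi^{-1}(y)=\Xi^{-1}(qy)+o_*$ and $W\circ\chi^{-1}=W+o_*$. Hence
\begin{align*}
e_i(\phi(y))&=\phi\big(y+\theta_i+v_i(\chi^{-1}y)\big)-\phi(y+\theta_i)\\
&=\frac{b\epsilon_i}q\Big(D\phi(y+\theta_i)\,W(y)\cos\big(2\pi\Xi^{-1}(qy)\big)+o_*\Big).
\end{align*}
Apply $(D\phi(y)^{-1}\partial_y)^r$ to the bracket. All terms are $o(q^r)$, except the one in which every derivative falls on the cosine. The derivatives of $\Xi^{-1}$ are bounded uniformly in $b\le1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
We construct $\phi_0=\id$ and $\phi_j=\phi_{j-1}\circ\chi_j$, and we put $F_{i,j}=\phi_jR_{\theta_i}\phi_j^{-1}$. Once $\phi_{j-1}$ is fixed, $\chi_j$ can be taken as $C^0$-close to the identity as we wish, and $F_{i,j}$ as $C^1$-close to $F_{i,j-1}$ as we wish. So we can arrange three things.
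\begin{itemize}
\item The $\phi_j$ converge uniformly to a homeomorphism $\phi$.
\item The $F_{i,j}$ converge in $C^1$ to diffeomorphisms $F_i=\phi R_{\theta_i}\phi^{-1}$.
\item A strict lower bound obtained at step $j$, for one Fourier coefficient of $\phi_j-\id$ or for one difference quotient of $\phi_j$, remains true in the limit.
\end{itemize}
It remains to make the $F_i$ of class $C^k$ and $\phi$ irregular. In (b) we obtain $D\phi_j(0)\to\infty$, so that $\phi$ is not Lipschitz.

\emph{Part (a).} Here $\liminf q^{k-s}\|q\theta\|=0$. Take $\chi_j$ as in (\ref{chi}), with $\beta=0$, $q=q_j$ and $b=jq_j^{1-s}$. By Lemma \ref{step} and convexity,
$$\|F_{i,j}-F_{i,j-1}\|_{C^k}\le C\Gamma(\phi_{j-1})\,j\,q_j^{k-s}\|q_j\theta\|.$$
This is less than $2^{-j}$ for a suitable large $q_j$, so $F_i\in C^k$. On the other hand,
$$\phi_j=\phi_{j-1}+\frac b{2\pi q_j}D\phi_{j-1}\sin2\pi q_jx+o(b/q_j).$$
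The map $\phi_{j-1}$ is smooth and $D\phi_{j-1}$ has mean $1$. So for large $q_j$, the Fourier coefficient of $\phi_j-\id$ at $q_j$ exceeds $jq_j^{-s}/(8\pi)$ in modulus. Functions in $\Lambda^s$ have Fourier coefficients $O(q^{-s})$. Hence $\phi\notin\Lambda^s$.

\emph{Part (b) for $k\notin\N$.} Take $\beta=0$ and $b_j=1/(2\Gamma(\phi_{j-1}))$. Choose $q_j\ge2q_{j-1}$ large, with $q_j^{k-1}\|q_j\theta\|\le C$. Lemma \ref{step} gives
$$\|D^r(F_{i,j}-F_{i,j-1})\|_0\le Cq_j^{r-k}\qquad(0\le r\le\lceil k\rceil).$$
With $\alpha=k-\lfloor k\rfloor$, we have $\sum_j\min(q_j^{-\alpha},q_j^{1-\alpha}|x-y|)\le C|x-y|^\alpha$. So $F_i\in C^k$. If $\sum b_j$ were finite, $\Gamma(\phi_j)$ would be bounded and $b_j$ would be bounded below, which is absurd. Hence $D\phi_j(0)=\prod_{l\le j}(1+b_l)\to\infty$.

\emph{Part (b) for $k\in\N$.} We claim that for every $\varepsilon>0$ there is a smooth $\Phi$ with
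$$\Phi(0)=0,\quad D\Phi(0)>2,\quad\|\Phi-\id\|_0\le\varepsilon,\quad\|\Phi R_{\theta_i}\Phi^{-1}-R_{\theta_i}\|_{C^k}\le3\varepsilon\ \text{ for all }i.$$
This suffices. Conjugation by $\phi_{j-1}$ is continuous in the $C^k$ topology, so we can take for $\chi_j$ such a map $\Phi$, with $\varepsilon$ so small that $\|F_{i,j}-F_{i,j-1}\|_{C^k}\le2^{-j}$.

If $\liminf q^{k-1}\|q\theta\|=0$, two successive maps (\ref{chi}) with $\beta=0$ and $b=1/2$ give $\Phi$.

Now let $d=1$, and use only integers $q$ with $q^{k-1}\|q\theta\|\le C$. We compose $n$ maps (\ref{chi}) with $b=1/n$, where $n$ is large, choosing each $q$ large in terms of all earlier data. Let $\Phi_l$ be the composition of the first $l$ maps, and let $u_l=D^k(\Phi_lR_\theta\Phi_l^{-1})$, so that $u_0=0$. Each factor has derivative within $2/n$ of $1$. Hence $\Gamma(\Phi_l)\le C$, and $D\Phi_n(0)>2$ because $(1+1/n)^n>2$. The changes in the derivatives of order less than $k$ are as small as we wish, so only $u_l$ needs attention.

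The function $W=W_l$ used at step $l$ will satisfy $\|W_l\|_0\le3$. Then $\|u_l-u_{l-1}\|_0\le C/n$ by Lemma \ref{step}. Also $u_l-u_{l-1}$ is the derivative of an arbitrarily small periodic function, so it is almost orthogonal to $u_{l-1}$ in $L^2(\T)$. By induction, $\|u_l\|_{L^2}^2\le Cl/n^2\le C/n$.

For large $n$, the closed set $Z_l=\{|u_{l-1}\circ\Phi_{l-1}|\ge\varepsilon\}$ therefore has measure at most $1/3$. Take a continuous function with values in $[0,2]$ and mean $1$ that vanishes on $Z_l$. Since $\theta$ is irrational, this function is within $1/n$ of some $W_l=1+\beta(\cdot+\theta)-\beta$, with $\beta$ a trigonometric polynomial and $\beta(0)=0$. With this choice, Lemma \ref{step} gives $|u_l|\le|u_{l-1}|+C/n^2$ on $\Phi_{l-1}(Z_l)$, and $|u_l|\le\varepsilon+C/n$ elsewhere. Hence $\|u_n\|_0\le\varepsilon+C/n\le2\varepsilon$, and $\Phi=\Phi_n$ proves the claim. \qed

\subsection{Proof of Corollary \ref{c1}}
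If $k>1+\nu$, apply Theorem \ref{main}. Let $k\le1+\nu$.

If $\nu\ge1$, take an irrational $\alpha$ whose continued fraction denominators satisfy $q_{n+1}\asymp q_n^\nu$. Then $(\alpha,0,\dots,0)\in\DC(\nu)$ and $\liminf q^{k-1}\|q\alpha\|<\infty$. Take $f_1$ from Theorem \ref{sharp}(b) with $d=1$, and let $f_2=\dots=f_d=\id$.

If $\nu<1$, then $k\notin\N$. By Theorem \ref{sharp}(b) it is enough to find $\theta$ with $0<\liminf q^\nu\|q\theta\|<\infty$. For $\nu=1/d$ take a badly approximable vector. For $\nu>1/d$ there are vectors for which this lower limit equals $1$, by \cite{BS}. \qed

\end{document}
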